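# Reduction scheme of wildly ramified ℓ-adic sheaves on the projective line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Katz's algorithm builds every tame rigid local system on the projective line from one of rank one. Once the Fourier transform is added, the algorithm also covers irregular connections. For wildly ramified ℓ-adic sheaves it has been available only when the characteristic is large compared with the rank. We prove it in every characteristic and every rank. We also treat every other value of the rigidity index: irreducible sheaves of index $0$ reduce to 13 families, and those of index $\mathrm{idx}<0$ reduce to rank at most $6-3\,\mathrm{idx}$. The main tool is a canonical form for arbitrary representations of a wild inertia group, including those not induced from characters.

## 1. Introduction

### 1.1 Background

Katz [K4] proved that an irreducible rigid local system on $\mathbb P^1$ with tame singularities can be reduced to rank one by middle convolutions and twists. His theorem holds for complex local systems and for ℓ-adic sheaves in any characteristic. It leaves out the wildly ramified rigid sheaves, such as the Kloosterman and Airy sheaves. Katz also proved that the Fourier transform preserves the rigidity index, and Bloch and Esnault [BE] proved the same for connections.

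Arinkin [Ar] then showed that every irreducible rigid connection reduces to rank one if the Fourier transform is allowed. The result is also attributed to an unpublished letter of Deligne, which we have not seen. Arinkin's argument carries over to ℓ-adic sheaves except for one local estimate, whose proof needs the denominators of the slopes to be prime to the characteristic $p$. The ℓ-adic algorithm has therefore been used under the assumption that $p$ is large compared with the rank; see [Ja]. To our knowledge no proof without such an assumption has appeared.

For differential equations there is also a theory beyond the rigid case. Kostov [Ko] studied the Fuchsian types of index $0$. Oshima [Os] showed that Fuchsian equations of a fixed negative index reduce to finitely many types, and Hiroe and Oshima [HO] extended this to unramified irregular singularities. Rains [Ra] studied related reductions by means of rational surfaces.

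Kawakami, Nakamura and Sakai [KNS] describe an irregular singular point by its *spectral type*, a refining sequence of partitions read off from the Hukuhara–Turrittin–Levelt canonical form. With spectral types and the Laplace transform, they arrange the equations of index $-2$ into a finite scheme. We extend their notion of spectral type to characteristic $p$ and use it in the non-rigid case.

The obstacle is that the usual canonical form is not available there. When $p$ divides the rank, an irreducible local monodromy need not be induced from a character. We show that it nevertheless has a spectral type, and that this spectral type computes Swan conductors as it computes irregularities in characteristic $0$.

### 1.2 Wild local monodromy

Let $k$ be an algebraically closed field of characteristic $p>0$, let $\ell\ne p$ be a prime, and let $I$ be the absolute Galois group of $k((t))$. A *representation* is a continuous finite-dimensional representation of $I$ over $\overline{\mathbb Q}_\ell$, and a *character* is one of rank one. We write $\mathrm{Sw}$ for the Swan conductor, $\mathrm{Hom}(V,W)$ for the representation $V^\vee\otimes W$, and
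$$\delta(V)=\operatorname{rk}V+\operatorname{Sw}V-\dim V^I .$$
An irreducible representation has a single slope, namely $\operatorname{Sw}V/\operatorname{rk}V$. Those of slope $0$ are the tame characters.

**Theorem 1.1 (canonical form).** *Let $a,b$ be coprime positive integers. There are a set $\Gamma_{a/b}$ and a bijection $(c,U)\mapsto V(c,U)$ onto the isomorphism classes of irreducible representations of slope $a/b$. Here $c\in\Gamma_{a/b}$, and $U$ runs over the classes of irreducible representations of slope $<a$. If $g=\operatorname{rk}U$ and $g'=\operatorname{rk}U'$, then $\operatorname{rk}V(c,U)=bg$ and*
$$
\operatorname{Sw}\operatorname{Hom}\bigl(V(c,U),V(c',U')\bigr)=
\begin{cases}
a(b-1)gg'+\operatorname{Sw}\operatorname{Hom}(U,U') & (c=c'),\\
ab\,gg' & (c\ne c').
\end{cases}\tag{1.1}
$$

There is no condition on $p$. We fix these bijections once and for all. Passing from $V(c,U)$ to $U$ lowers the rank if $b>1$ and lowers the Swan conductor if $b=1$. Repeating the passage therefore ends at a tame character.

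This lets us attach formal connections $M(W)$ over $\mathbb C((t))$ to any finite set of irreducible representations $W$.

- Distinct tame characters are sent to non-isomorphic regular connections of rank one.
- $V(c,U)$ is sent to the direct image of $e^{\gamma_c t^{-a}}\otimes M(U)$ under $t\mapsto t^b$. The constants $\gamma_c\in\mathbb C^\times$ are chosen so that the $\gamma_c^{\,b}$ are distinct.

The irregularities of these connections obey the recursion (1.1). For different slopes, both the Swan conductor and the irregularity are given by the larger slope. Hence $\operatorname{Sw}\operatorname{Hom}(W,W')$ is the irregularity of $\operatorname{Hom}(M(W),M(W'))$.

Every representation can be written as $V=\bigoplus_W W\otimes N_W$, where the $W$ are distinct irreducible representations and the $N_W$ are tame and unipotent [K4, §3.1]. Let $m_{W,1}\ge m_{W,2}\ge\cdots$ be the partition conjugate to the Jordan type of $N_W$. A pair $\beta=(W,h)$ with $m_\beta=m_{W,h}>0$ is called a *block* of $V$. We have
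$$\dim\operatorname{Hom}(W,V)^I=m_{W,1},\qquad \dim\operatorname{End}(V)^I=\sum_\beta m_\beta^2 .\tag{1.2}$$

**Definition (spectral type).** Let $V$ have rank $n$. Let $q_1,\dots,q_n$ be the exponential factors of the connections $M(W)$ attached to its composition factors. They are Puiseux polynomials in $1/t$. For $y>0$, let $\pi_y$ be the partition of $n$ defined by the relation $\deg(q_i-q_j)<y$. Let $\pi_0$ be the partition to which each block $(W,h)$ contributes $\operatorname{rk}W$ parts equal to $m_{W,h}$. The refining family $(\pi_y)_{y\ge0}$ is the *spectral type* of $V$.

If all the $W$ are characters, the family changes only at integers, and we recover a refining sequence of partitions in the sense of [KNS]. Write $|\pi|^2$ for the sum of the squares of the parts of $\pi$. Then
$$\delta(\operatorname{End}V)=n^2-\sum_\beta m_\beta^2+\int_0^\infty\bigl(n^2-|\pi_y|^2\bigr)\,dy.\tag{1.3}$$

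**Example.** If $V$ is irreducible of rank $n$ and $a=\operatorname{Sw}V$ is prime to $n$, then $\operatorname{Sw}\operatorname{End}V=a(n-1)$. The connection $\operatorname{End}M(V)$ has $n(n-1)$ slopes equal to $a/n$. If $n>1$ is a power of $p$, however, *every* slope of $\operatorname{End}V$ is smaller than $a/n$, by (R2) below. Only the totals agree. This is why counting slopes as in characteristic $0$ does not work.

### 1.3 Reduction scheme

By a *sheaf* we mean a lisse $\overline{\mathbb Q}_\ell$-sheaf on a dense open subset of $\mathbb P^1_k$, up to shrinking that subset. Let $\mathcal F$ have rank $n$ and local monodromies $V_x$, and let $j$ be the inclusion of the open subset. The rigidity index is
$$\operatorname{idx}\mathcal F=\chi(\mathbb P^1,j_*\mathcal End\,\mathcal F)=2n^2-\sum_x\delta(\operatorname{End}V_x).\tag{1.4}$$
An irreducible sheaf is *rigid* if its index is $2$. The spectral type of $\mathcal F$ is the collection of the spectral types of those $V_x$ on which $I$ does not act by scalars.

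We use three invertible operations: tensoring with a sheaf of rank one, pulling back by a Möbius transformation, and the Fourier transform. Each preserves the index.

**Theorem 1.2.** *Let $p$ be arbitrary and let $\mathcal F$ be an irreducible sheaf. The three operations transform $\mathcal F$ into an irreducible sheaf $\mathcal G$ with $\operatorname{rk}\mathcal G\le\operatorname{rk}\mathcal F$ and the following properties.*

1. *If $\operatorname{idx}\mathcal F>0$, then $\mathcal G$ has rank one. Thus every irreducible rigid sheaf is obtained from the constant sheaf by the three operations.*
2. *If $\operatorname{idx}\mathcal F=0$, then $\mathcal G$ belongs to one of the 13 families of Section 2.*
3. *If $\operatorname{idx}\mathcal F<0$, then $\operatorname{rk}\mathcal G\le 6-3\operatorname{idx}\mathcal F$. For each negative index, the sheaves $\mathcal G$ have finitely many spectral types.*

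In (2) and (3) we do not determine which of these types are realized for a given $p$.

Several ideas in the proof have earlier sources. Using Laumon's local Fourier transform to remove $p$ from the rank goes back to Henniart's proof of the numerical local Langlands conjecture [He]. For finite residue fields, a formula of the same shape as (1.1) is known on the automorphic side [BHK, BH], and it can be transferred by the local Langlands correspondence. Our proof does not use that correspondence. The two reduction steps, and the choice of an optimal constituent at each point, follow [K4] and [Ar]. The bound in (3) is the one Oshima found for Fuchsian equations.

Section 2 lists the families of index $0$. Section 3 recalls the Fourier transform and gives the reduction steps. Section 4 proves the two theorems. A computation with partitions is placed in the appendix.

## 2. List of reduced types of index zero

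In this section $d$ is a positive integer. Each local monodromy is given up to tensoring with a character, and points with scalar monodromy are omitted.

Three families are tame and have three singular points. Their partitions $\pi_0$ are
$$(d^3),(d^3),(d^3);\qquad (2d,2d),(d^4),(d^4);\qquad (3d,3d),(2d,2d,2d),(d^6),$$
where an exponent denotes repetition.

The other ten families have rank $2d$, and their singular points are of the following kinds.

| Symbol | Local monodromy | Weight |
|---|---|---|
| $1$ | tame, with $\pi_0=(d,d)$ | $1$ |
| $a+1$ | $\chi_1^{\oplus d}\oplus\chi_2^{\oplus d}$, with $\operatorname{Sw}(\chi_1^{-1}\chi_2)=a\ge1$ | $a+1$ |
| $\frac a2+1$ | $W^{\oplus d}$, with $W$ irreducible of rank $2$ and $\operatorname{Sw}W=a$ odd | $\frac{a+3}2$ |

The weights add up to $4$. This gives the singularity patterns
$$1+1+1+1,\qquad 2+1+1,\qquad \tfrac32+1+1,\qquad 3+1,\qquad \tfrac52+1,$$
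$$2+2,\qquad 2+\tfrac32,\qquad \tfrac32+\tfrac32,\qquad 4,\qquad \tfrac72 .$$

**Remark 2.1.** These are the ten patterns in the degeneration scheme of the classical Painlevé equations [OO], [KNS, §1.1]. The list is the same for $p=2$, although $W$ is then not induced from a tame extension.

## 3. Fourier transform

### 3.1 Known facts

We use the following results.

**(R1)** [K2, Ch. 1]. Swan conductors are integers. If $W,W'$ are irreducible with different slopes, then all slopes of $\operatorname{Hom}(W,W')$ equal the larger of the two. If $p\nmid b$, restriction to the group $I_b$ of $k((t^{1/b}))$ multiplies slopes by $b$.

**(R2)** [AS, Sa]. Let $s>0$ be rational, and let $b'$ be the prime-to-$p$ part of its denominator. In the upper numbering, $I^s/I^{s+}$ is abelian, and the stabilizer in $I$ of each of its nontrivial characters is $I_{b'}$. If $s$ is an integer, each such character extends to a character of $I$ of slope $s$.

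Indeed, the refined Swan conductor embeds these characters equivariantly in the line $k\,t^{-s}dt/t$. For integral $s$, Artin–Schreier–Witt characters give every point of this line.

**(R3)** [K1]. Every representation of $I$ is the monodromy at $0$ of a lisse sheaf on $\mathbb G_m$ that is tame at $\infty$.

**(R4)** [La, §§1.2, 2.3, 2.4]. The Fourier transform $\mathrm{FT}$ is an autoequivalence of $D^b_c(\mathbb A^1,\overline{\mathbb Q}_\ell)$. The local Fourier transform $\Phi=\mathcal F^{(0,\infty)}$ is an exact equivalence from all representations onto those with slopes $<1$. It satisfies
$$\operatorname{rk}\Phi V=\operatorname{rk}V+\operatorname{Sw}V,\qquad \operatorname{Sw}\Phi V=\operatorname{Sw}V .$$
Let $\mathcal V$ extend $V$ as in (R3), and let $j:\mathbb G_m\to\mathbb A^1$ be the inclusion. Then $\mathrm{FT}(j_!\mathcal V[1])$ restricts on $\mathbb G_m$ to $\mathcal V'[1]$. The sheaf $\mathcal V'$ is lisse, is tame at $0$, and has monodromy $\Phi V$ at $\infty$.

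**(R5)** [K3, §§7.3–7.5], [K4, §3.0]. Let $\mathcal F$ be irreducible of rank $n>1$. The Fourier transform of its middle extension is the middle extension of an irreducible sheaf $\widehat{\mathcal F}$ of the same index. For a representation $V$ with slopes $s_1,\dots,s_n$, put $\varphi(V)=\sum_i\max(1,s_i)$. Then
$$\operatorname{rk}\widehat{\mathcal F}=\sum_{x\in\mathbb A^1}\delta(V_x)+\varphi(V_\infty)-n.\tag{3.1}$$
Suppose that $V_\infty=\rho^{\oplus n}$ for a nontrivial tame character $\rho$. Then $\widehat{\mathcal F}$ is lisse on $\mathbb G_m$ and has slopes $\le1$ at $\infty$. Its monodromy at $0$, modulo invariants, is $\eta^{\oplus n}$ for a nontrivial tame character $\eta$.

### 3.2 Two reduction steps

Let $\mathcal F$ be irreducible of rank $n>1$, and let $S$ be a finite set containing its singular points.

**Proposition 3.1.** *Suppose there are characters $\chi_x$ ($x\in S$) such that either*
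$$\sum_{x\in S}\delta(\chi_x^{-1}V_x)<2n,\tag{I}$$
*or, for some $x_0\in S$,*
$$\varphi(\chi_{x_0}^{-1}V_{x_0})+\sum_{x\ne x_0}\delta(\chi_x^{-1}V_x)<2n.\tag{II}$$
*Then the three operations transform $\mathcal F$ into an irreducible sheaf of smaller rank.*

*Proof.* In case (I), move a point outside $S$ to $\infty$. Tensoring translates of the extensions in (R3) gives a rank one sheaf $\mathcal L$, lisse on $\mathbb A^1\setminus S$, with monodromy $\chi_x$ at each $x\in S$ and tame at $\infty$. The sheaf $\mathcal G=\mathcal F\otimes\mathcal L^{-1}$ has scalar tame monodromy $\rho^{\oplus n}$ at $\infty$.

Let $D<2n$ be the left side of (I). If $\rho$ were trivial, we would have $\chi(\mathbb P^1,j_*\mathcal G)=2n-D>0$. Then $\mathcal G$ or its dual would have an invariant vector, which is impossible. Hence $\rho$ is nontrivial.

By (R5), $\widehat{\mathcal G}$ has rank $D\ge n$, and its monodromy at $0$ is $\eta^{\oplus n}\oplus 1^{\oplus(D-n)}$. Tensor it with the Kummer sheaf whose monodromy at $0$ is $\eta^{-1}$, and apply the Fourier transform again. By (3.1), the result has rank $D-n<n$.

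In case (II), move $x_0$ to $\infty$. By (R3) and a Kummer twist, there is a rank one sheaf, lisse on $\mathbb A^1$, whose monodromy at $\infty$ is $\chi_{x_0}$ up to a tame character. So we can choose $\mathcal L$ with monodromy $\chi_x$ at each finite $x\in S$, no other finite singular point, and monodromy $\chi_{x_0}$ at $\infty$ up to a tame character. A tame twist does not change $\varphi$. By (3.1), the Fourier transform of $\mathcal F\otimes\mathcal L^{-1}$ has rank less than $n$. ∎

We call $\mathcal F$ *reduced* if $n>1$ and neither (I) nor (II) holds for any choice of characters. By Proposition 3.1, every irreducible sheaf can be transformed, without increasing its rank, into one that is reduced or has rank one.

## 4. Derivation and calculations

### 4.1 Swan conductors and the local Fourier transform

**Proposition 4.1.** *For all representations $V$ and $W$,*
$$\operatorname{Sw}\operatorname{Hom}(\Phi V,\Phi W)=\operatorname{Sw}\operatorname{Hom}(V,W)+\operatorname{Sw}V\cdot\operatorname{Sw}W .$$

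*Proof.* For $A,B\in D^b_c(\mathbb A^1)$, put $\langle A,B\rangle=\sum_r(-1)^r\dim\operatorname{Ext}^r(A,B)$. This form is bilinear on the Grothendieck group, and $\mathrm{FT}$ preserves it.

Let $i$ be the inclusion of the origin and put $\Delta=i_*\overline{\mathbb Q}_\ell$. Let $\mathcal A,\mathcal B$ be lisse on $\mathbb G_m$. Adjunction and the Grothendieck–Ogg–Shafarevich formula give
$$\langle j_!\mathcal A,j_!\mathcal B\rangle=-(\operatorname{Sw}_0+\operatorname{Sw}_\infty)\,\mathcal Hom(\mathcal A,\mathcal B),\qquad
\langle j_!\mathcal A,\Delta\rangle=0,\qquad \langle\Delta,\Delta\rangle=1 .$$
Also $\langle\Delta,j_!\mathcal B\rangle=0$. Indeed $i^!j_!\mathcal B=i^*Rj_*\mathcal B[-1]$, and the groups $H^0$ and $H^1$ of inertia have the same dimension.

Extend $V,W$ to $\mathcal V,\mathcal W$ by (R3), and put $A=j_!\mathcal V[1]$ and $B=j_!\mathcal W[1]$. Then
$$\langle A,B\rangle=-\operatorname{Sw}\operatorname{Hom}(V,W).$$
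The stalk of $\mathrm{FT}(A)$ at $0$ is $R\Gamma_c(\mathbb G_m,\mathcal V)[2]$, whose Euler characteristic is $-\operatorname{Sw}V$. In the Grothendieck group we therefore have
$$\mathrm{FT}(A)=j_!\mathcal V'[1]-(\operatorname{Sw}V)\,\Delta ,$$
and similarly for $B$. Since $\mathcal V'$ and $\mathcal W'$ are tame at $0$,
$$\langle \mathrm{FT}(A),\mathrm{FT}(B)\rangle=-\operatorname{Sw}\operatorname{Hom}(\Phi V,\Phi W)+\operatorname{Sw}V\cdot\operatorname{Sw}W .$$
Equating the two values proves the proposition. ∎

### 4.2 Derivation of the canonical form

*Proof of Theorem 1.1.* Put $s=a/b$.

**The case $p\nmid b$.** Let $\Gamma_{a/b}$ be a set of representatives for the $I$-orbits of nontrivial characters of $I^s/I^{s+}$. By (R2), each $c\in\Gamma_{a/b}$ has stabilizer $I_b$. We have $I^s=(I_b)^a$, so (R2) applied to $I_b$ extends $c$ to a character $\chi_c$ of $I_b$ of slope $a$. Identify $I_b$ with $I$ by means of the uniformizer $t^{1/b}$.

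Let $V$ be irreducible of slope $s$. The characters of $I^s$ occurring in $V$ form one orbit, represented by a unique $c$. By Clifford theory, $V$ is induced from its $c$-isotypic part, which is an irreducible representation of $I_b$. Write this part as $\chi_c\otimes U$. Then $(I_b)^a$ acts trivially on $U$, so $U$ has slope $<a$.

Conversely, let $U$ be irreducible of slope $<a$, and put
$$V(c,U)=\operatorname{Ind}_{I_b}^I(\chi_c\otimes U).$$
The $b$ conjugates of $c$ are distinct. Hence this representation is irreducible of slope $s$, and it determines $c$ and $U$. This gives the bijection and the formula for the rank.

Now restrict $\operatorname{Hom}(V(c,U),V(c',U'))$ to $I_b$. It splits into $b^2$ summands of rank $gg'$, one for each pair of conjugates of $c$ and $c'$. If the two conjugates differ, all slopes of the summand equal $a$. They agree for exactly $b$ summands when $c=c'$, and for none otherwise. A summand for which they agree has Swan conductor $\operatorname{Sw}\operatorname{Hom}(U,U')$. Summing and dividing by $b$, as in (R1), gives (1.1).

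**The case $p\mid b$.** Here $p\nmid a$, so $p\nmid a+b$. An irreducible representation of slope $a/b$ has rank $bg$ and Swan conductor $ag$ for some integer $g$. By (R4), $\Phi$ is a bijection from these representations onto the irreducible ones of slope $a/(a+b)$, and it takes rank $bg$ to rank $(a+b)g$.

The first case applies to the slope $a/(a+b)$. Put $\Gamma_{a/b}=\Gamma_{a/(a+b)}$, and define $V(c,U)$ as the inverse image under $\Phi$ of the representation with parameters $(c,U)$. The condition on $U$ is still that its slope be $<a$.

By Proposition 4.1, the required Swan conductors are obtained by subtracting $a^2gg'$ from those for the slope $a/(a+b)$. Since
$$a(a+b-1)-a^2=a(b-1),\qquad a(a+b)-a^2=ab,$$
we obtain (1.1). ∎

**Corollary 4.2.**

1. *If $W,W'$ are irreducible of the same slope $s=a/b>0$, written in lowest terms, then*
$$\operatorname{Sw}\operatorname{Hom}(W,W')\ge s\,(1-1/b)\operatorname{rk}W\operatorname{rk}W'.$$
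2. *If $W$ is irreducible of rank $>1$, then $\chi^{-1}W$ has non-integral slope for some character $\chi$.*

*Proof.* The first assertion follows from (1.1). If the slope of $W$ is a positive integer, the case $b=1$ above gives a twist with smaller Swan conductor. Repeat this. The process cannot reach slope $0$, because $W$ has rank $>1$. ∎

### 4.3 The index of a reduced sheaf

From now on $\mathcal F$ is reduced of rank $n$, and $C=-\operatorname{idx}\mathcal F$. For a block $\beta=(W,h)$ of $V_x$, put
$$w_\beta=m_\beta\operatorname{rk}W,\qquad
e_\beta=n+\frac{\operatorname{Sw}\operatorname{Hom}(W,V_x)-m_\beta}{\operatorname{rk}W}.$$
By (1.2),
$$\sum_\beta w_\beta=n,\qquad \sum_\beta w_\beta e_\beta=\delta(\operatorname{End}V_x),\qquad
e_\beta\ge\frac{\delta(\operatorname{Hom}(W,V_x))}{\operatorname{rk}W}\ge0.\tag{4.1}$$
Let $u_x$ be the smallest $e_\beta$ at $x$, and put $A=\sum_{x\in S}u_x-2n$. Then (1.4) becomes
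$$C=nA+\sum_{x\in S}\ \sum_{\beta\text{ at }x}w_\beta(e_\beta-u_x).\tag{4.2}$$

Suppose that $V_x$ has a constituent of rank $>1$. By Corollary 4.2, choose $\chi$ so that the twist of this constituent by $\chi^{-1}$ has slope $s=a/b$ with $b\ge2$. Let $B$ be the set of blocks $(W,h)$ at $x$ for which $\chi^{-1}W$ has slope $s$. Each such $W$ has rank divisible by $b$, so we may write $\sum_{\beta\in B}w_\beta=m=bg$. Put
$$T=\varphi(\chi^{-1}V_x)\ \text{ if } s<2,\qquad T=2n\ \text{ if } s>2.$$
In both cases $T\ge n$.

**Lemma 4.3.** *For $\beta=(W,h)\in B$,*
$$e_\beta-T\ \ge\ \frac{n-m}{b}+\frac{(b-2)m}{b^2}+\Bigl(\frac m{b^2}-\frac{m_\beta}{\operatorname{rk}W}\Bigr),\tag{4.3}$$
*and each term on the right is nonnegative. In particular, $e_\beta\ge n$ whenever $\operatorname{rk}W>1$.*

*Proof.* The last term is nonnegative because $m_\beta\operatorname{rk}W\le m$ and $\operatorname{rk}W\ge b$. Let $s_i$ run over the $n-m$ slopes of $\chi^{-1}V_x$ different from $s$. By (R1) and Corollary 4.2,
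$$e_\beta\ge\sum_i\bigl(1+\max(s,s_i)\bigr)+m\kappa+\Bigl(\frac m{b^2}-\frac{m_\beta}{\operatorname{rk}W}\Bigr),
\qquad \kappa=1+s\Bigl(1-\frac1b\Bigr)-\frac1{b^2}.$$

The slope $s_i$ contributes $\max(1,s_i)$ to $T$ if $s<2$, and $2$ if $s>2$. Since $s\ge1/b$, the term $1+\max(s,s_i)$ exceeds this contribution by at least $1/b$.

Each of the $m$ slopes equal to $s$ contributes $1$, $s$ or $2$ to $T$, according to the three cases below:
$$
\begin{aligned}
1/b\le s<1&:\quad \kappa-1\ge (b-2)/b^2,\\
1<s\le 2-1/b&:\quad \kappa-s\ge (b-2)/b,\\
s\ge 2+1/b&:\quad \kappa-2\ge (b-2)(b+1)/b^2 .
\end{aligned}
$$
Each right side is at least $(b-2)/b^2$, and (4.3) follows. ∎

**Lemma 4.4.** *Let $x\in S$, and let $T'$ be either $2n$ or $\varphi(\chi^{-1}V_x)$ for a character $\chi$. Then*
$$T'+\sum_{y\ne x}u_y\ge2n.$$
*Moreover $A\ge0$, and hence $C\ge0$.*

*Proof.* The inequality is clear if $T'=2n$. Suppose that some $u_y$ with $y\ne x$ is attained at a constituent of rank $>1$. Then $u_y\ge n$ by Lemma 4.3, and $T'\ge n$, so the inequality holds. Otherwise (4.1) gives characters $\chi_y$ with $u_y\ge\delta(\chi_y^{-1}V_y)$ for all $y\ne x$. The inequality then holds because (II) fails.

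If every $u_x$ is attained at a character, then $A\ge0$ because (I) fails. If some $u_x$ is attained at a constituent of rank $>1$, then $u_x\ge T$ by Lemma 4.3, and the first assertion gives $A\ge0$. Finally, $C\ge0$ by (4.2). ∎

For a block $\beta$ at $x$, put
$$\varepsilon_\beta=e_\beta+\sum_{y\ne x}u_y-2n=e_\beta-u_x+A\ \ge 0.$$
By (4.2) and Lemma 4.4, for any set $B'$ of blocks at $x$ and any $T'$ as in that lemma,
$$C\ \ge\ \sum_{\beta\in B'}w_\beta\,\varepsilon_\beta\ \ge\ \sum_{\beta\in B'}w_\beta\,(e_\beta-T').\tag{4.4}$$

### 4.4 Wild points of a reduced sheaf

We call $x$ *standard* if $V_x$ has one of the following forms:

- (i) a character tensored with a tame representation;
- (ii) $\chi_1^{\oplus n/2}\oplus\chi_2^{\oplus n/2}$, where $\chi_1^{-1}\chi_2$ is a wild character;
- (iii) $W^{\oplus n/2}$, where $W$ is irreducible of rank $2$.

**Proposition 4.5.** *If some point is not standard, then $n\le3C$.*

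*Proof.* We use two elementary inequalities. For positive integers $g$ and $r$,
$$gr\ge(2g+r-1)/2.\tag{4.5}$$
If positive integers $m_\beta<g$ have sum at most $g$, then
$$g^2-\sum m_\beta^2\ge2(g-1).\tag{4.6}$$

**Suppose that $V_x$ has a constituent of rank $>1$.** Take $B$, $b$, $g$, $m$ and $T$ as in Lemma 4.3. Note that $\sum_Bm_\beta\le g$. Substituting (4.3) in (4.4) gives
$$C\ge g(n-m)+(b-2)g^2+\Bigl(g^2-\sum_{\beta\in B}m_\beta^2\Bigr).$$

- If $b\ge3$, then $C\ge(n-m)+m/3\ge n/3$.
- If $b=2$ and $m<n$, then $n\ge3$, and (4.5) gives $C\ge(n-1)/2\ge n/3$.
- If $b=2$, $m=n$ and all $m_\beta<g$, then $n\ge4$, and (4.6) gives $C\ge n-2\ge n/3$.

In the remaining case there is a single block, with $m_\beta=n/2$. Then $V_x$ has the form (iii).

**Suppose that all constituents of $V_x$ are characters, and that $V_x$ is not of the form (i).** Then $\pi_1$ has at least two parts. Two constituents lie in the same part exactly when their ratio is tame.

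Choose a part of size $\mu\le n/2$ and a constituent $\chi$ in it. Let $B'$ be the set of blocks in this part. The slopes of $\chi^{-1}V_x$ are integers, and exactly $\mu$ of them vanish. Therefore
$$T':=\varphi(\chi^{-1}V_x)=\operatorname{Sw}(\chi^{-1}V_x)+\mu,\qquad
e_\beta-T'=n-\mu-m_\beta\quad(\beta\in B').$$
Since $\sum_{B'}m_\beta=\mu$, inequality (4.4) gives
$$C\ge\mu(n-2\mu)+\Bigl(\mu^2-\sum_{\beta\in B'}m_\beta^2\Bigr).$$

If we can take $\mu<n/2$, then $n\ge3$, and (4.5) gives $C\ge(n-1)/2\ge n/3$. Otherwise $\pi_1=(n/2,n/2)$. If one of these two parts contains more than one block, then $n\ge4$, and (4.6) gives $C\ge n-2\ge n/3$. If each part is a single block, then $V_x$ has the form (ii). ∎

### 4.5 Proof of Theorem 1.2

Apply Proposition 3.1 until we reach a sheaf $\mathcal G$ that has rank one or is reduced. A sheaf of rank one has index $2$. A reduced sheaf has index $\le0$ by Lemma 4.4. This proves (1).

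Let $\mathcal G$ be reduced. If it has a point that is not standard, then $C>0$ and $n\le3C$ by Proposition 4.5. Suppose then that all its points are standard. We replace each point by a list of partitions of $n$.

- In case (i), we have $e_\beta=n-m_\beta$, and we take the single partition $\pi_0$.
- In case (ii), put $a=\operatorname{Sw}(\chi_1^{-1}\chi_2)$. Then $e_\beta=(a+1)n/2$ for both blocks, and we take $a+1$ copies of $(n/2,n/2)$.
- In case (iii), some twist of $W$ has odd Swan conductor $a$, and $\operatorname{Sw}\operatorname{End}W=a$ by (1.1). Then $e_\beta=(a+3)n/4$, and we take $(a+3)/2$ copies of $(n/2,n/2)$.

In each case, summing over the list gives
$$\delta(\operatorname{End}V_x)=\sum_\lambda\bigl(n^2-|\lambda|^2\bigr),\qquad u_x=\sum_\lambda(n-\max\lambda).$$
Discard the partitions with a single part. Since $A\ge0$, Lemma A.1 applies to the combined list, with the same number $C$.

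If $C>0$, the lemma gives $n\le3C+6$. If $C=0$, it leaves four possible lists. A point of the form (ii) or (iii) contributes at least two copies of $(n/2,n/2)$, so it can occur only in the list consisting of four such copies. Distributing the four copies among the points gives the ten patterns of Section 2. The other three lists give the three tame families. This proves (2) and the bound in (3).

Finally, fix $C>0$. The rank is bounded, so $\sum_x\delta(\operatorname{End}V_x)=2n^2+C$ is bounded. Each point with non-scalar monodromy contributes at least $1$ to this sum, so the number of such points is bounded. By (1.3), the degrees $\deg(q_i-q_j)$ are bounded, and they lie in $\frac1{n!}\mathbb Z$. Hence only finitely many spectral types occur. ∎

## Appendix A. Lists of partitions

The following lemma is known from the Fuchsian theory [Ko, Os]. We include a proof for completeness.

**Lemma A.1.** *Let $\lambda^1,\dots,\lambda^N$ be partitions of $n$, each with at least two parts, and with largest parts $m_1\ge\dots\ge m_N$. Put*
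$$A=\sum_j(n-m_j)-2n,\qquad C=\sum_j\bigl(n^2-|\lambda^j|^2\bigr)-2n^2,$$
*and assume $A\ge0$. If $C=0$, then each $\lambda^j$ has equal parts, and the numbers of parts are $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. If $C>0$, then $n\le3C+6$.*

*Proof.* We have $C=nA+\sum_jc_j$, where $c_j=\sum_i\lambda^j_i(m_j-\lambda^j_i)\ge0$. Also $C$ is even.

If $C=0$, then $A=0$ and each partition has equal parts. The numbers $r_j$ of parts satisfy $\sum_j(1-1/r_j)=2$, whose solutions are those listed.

Let $C>0$. If $A>0$, then $n\le C$. Assume therefore that $A=0$, so that some partition has unequal parts. For any such partition:

- $c_j\ge m_j-1$;
- if $m_j\mid n$, at least two parts are smaller than $m_j$, so $c_j\ge2(m_j-1)$;
- $c_j\ge\rho(m_j-\rho)$, where $\rho$ is the remainder of $n$ modulo $m_j$.

The first two estimates prove the bound whenever a partition with unequal parts has $m_j\ge n/3$, or has $m_j\ge n/6$ and $m_j\mid n$. Suppose that there is no such partition.

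Then $m_1\le n/2$, so $A=0$ forces $N=3$ or $N=4$. If $N=4$, all the $m_j$ equal $n/2$, which is excluded. Hence $N=3$ and $m_1+m_2+m_3=n$.

Since $m_1\ge n/3$, the partition $\lambda^1$ has equal parts, and $m_1$ is $n/3$ or $n/2$. The first value makes all the $m_j$ equal to $n/3$, which is excluded. So $m_1=n/2$ and $n/4\le m_2<n/2$.

If $\lambda^2$ had equal parts, then $(m_2,m_3)$ would be $(n/3,n/6)$ or $(n/4,n/4)$, and $\lambda^3$ would be an excluded partition. Thus $\lambda^2$ has unequal parts, and $n/4<m_2<n/3$. Its remainder is $\rho=n-3m_2$, and $m_2-\rho=4m_2-n$ is positive and even.

If $\rho=1$, then $C\ge m_2-1=(n-4)/3$. If $\rho\ge2$, then $C\ge2(m_2-2)>n/2-4$, and so $n<2C+8\le3C+6$. ∎
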